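# Almost all alternating links satisfy Fox's trapezoidal conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hironaka and Liechti proved that the Alexander polynomial of an alternating Coxeter link has only positive real zeros, and deduced Fox's trapezoidal conjecture for these links. We extend their theorem to a sector theorem valid for every nonsplit alternating link. From it we deduce Fox's conjecture for every large prime alternating knot or link whose diagram has no very large region and no very large winding number. In particular, the conjecture holds for all but a proportion $\exp(-c^\eta)$ of the prime alternating links with $c$ crossings.

## 1. Introduction

Let $D\subset S^2$ be a connected, reduced, oriented alternating diagram with $c\ge2$ crossings and Alexander polynomial $\Delta$. By Crowell [Cr] and Murasugi [Mu1], $\Delta(-t)$ equals, up to a unit,
$$f(t)=a_0+a_1t+\dots+a_dt^d,\qquad a_k=a_{d-k}>0,\quad d<c .$$
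Fox's trapezoidal conjecture [Fo] says that the $a_k$ increase strictly, possibly stay constant for a while, and then decrease strictly. Stoimenow [St1] conjectured the stronger inequalities $a_k^2\ge a_{k-1}a_{k+1}$.

### Previous results

Hironaka and Liechti [HL] showed that all zeros of $\Delta$ are real and positive for alternating Coxeter links, which implies both conjectures for them. Hirasawa and Murasugi [HM] proved the same for a class of quasi-rational links. Bounds on the zeros are also known for two-bridge knots [LM] and alternating Montesinos links [Is]. Hoste's conjectured general bound $\operatorname{Re}z>-1$ is false [HIS, Is].

Fox's conjecture is known for several families of alternating links, including:

- two-bridge links [Ha] and a class of algebraic links [Mu2];
- knots of genus two [OS], and more generally of genus at most four [St2];
- special alternating links, where log-concavity holds by Hafner, Mészáros and Vidinas [HMV] (see [KMP, GY] for generalizations of this case);
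- diagrammatic Murasugi sums of special alternating links in which all sums have length less than three, and links dominated by one twist region, by Azarpendar, Juhász and Kálmán [AJK];
- four-strand Turk's head links [Sa].

Weaker or related inequalities for all alternating links are proved in [AJK, Bo]. To my knowledge the conjecture is open, and was not known for a positive proportion of alternating links.

### New results

We use three parameters of $D$.

- $F$ is the largest number of edges around a region.
- $H$ is the difference between the largest and smallest index of a region. The index $h(R)$ is Alexander's winding number: it increases by one when we cross a strand from left to right.
- $\ell$ is the largest degree of a vertex within a single block of the Seifert graph. The vertices of this graph are the Seifert circles, its edges are the crossings, and its blocks are its maximal 2-connected subgraphs.

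Put $m=\min(\ell,HF)$, so that $m\ge 2$.

**Theorem 1.** Every nonzero root $z$ of $\Delta$ satisfies $|\arg z|\le\pi-2\pi/m$. Equivalently, $f(t)\neq0$ for $|\arg t|<2\pi/m$.

The bound is attained by every torus link $T(2,n)$. For $\ell=2$ it says that all zeros are real and positive. The real stability theorem of [HL] is the simplest case of the proof; see the remark in §2.

**Theorem 2.** There is an absolute constant $C$ such that the following hold for every prime diagram $D$ as above.

(a) $a_{k-1}<a_k$ for $1\le k\le c/(8F)$.

(b) $a_k^2>a_{k-1}a_{k+1}$ whenever $1\le k\le d/2$ and $k^4\ge C\,m^2F\,c^3\log^5c$.

(c) If $c\ge 8^4C\,m^2F^5\log^5c$, then $a_0<a_1<\dots<a_{\lfloor d/2\rfloor}$. In particular, Fox's conjecture holds for $D$.

For example, (c) applies to all sufficiently large prime alternating knots and links with $H,F\le c^{1/10}$. Nothing is assumed about fiberedness, crossing signs or Murasugi sums.

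**Theorem 3.** There is $\eta>0$ such that, for all large $c$, all but a proportion $\exp(-c^\eta)$ of the prime alternating links with $c$ crossings satisfy
$$a_0<a_1<\dots<a_{\lfloor d/2\rfloor}$$
for every orientation. The same links satisfy $d\ge c^{0.97}$, and $a_k^2>a_{k-1}a_{k+1}$ for $c^{0.95}\le k\le d-c^{0.95}$.

These results do not settle Fox's conjecture in full. Theorem 2 applies to knots, but Theorem 3 counts links with any number of components and does not give a density statement among knots alone.

## 2. The Seifert form

Write $\|\cdot\|_1$ for the trace norm.

**Lemma 4.** The link has a Seifert surface whose real Seifert form has, in a suitable basis, a matrix
$$V=\begin{pmatrix}P&X\\0&-Q\end{pmatrix}$$
of size at most $c$, with the following properties.

1. $P+P^T=I$ and $Q+Q^T=I$.
2. For nonzero complex vectors $u,v$, the numbers $u^*Pu$ and $v^*Qv$ have arguments of absolute value at most $\pi/2-\pi/\ell$.
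3. $\|X\|_1\le2c\log c$.

*Proof.* In an alternating diagram, crossings attached to the same side of a Seifert circle have the same sign, and crossings attached to opposite sides have opposite signs. A block lies on one side of each of its circles. So each block is a special alternating diagram, and has a sign.

Span the Seifert circles by disjoint discs, each properly embedded in one of the two balls bounded by $S^2$ and vertical near $S^2$. Add a half-twisted band at each crossing. Along a Seifert circle, the positive normal of the surface points to one side of the circle, and moving the disc to the other ball reverses that side. Choose the balls so that the normal always points to the side of the positive crossings.

The first homology of this surface is the space of flows on the Seifert graph. Give it the Euclidean norm inherited from $\mathbb R^c$. It is the orthogonal sum of the flow spaces of the blocks. Put $V(\alpha,\beta)=\operatorname{lk}(\alpha^+,\beta)$.

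Let $\alpha,\beta$ be cycles in different blocks, drawn close to $S^2$.

- If the blocks share no circle, the projections of $\alpha$ and $\beta$ are disjoint.
- If they share a circle and lie on the same side of it, then by planarity they attach along disjoint arcs. Again the projections can be made disjoint.
- If they lie on opposite sides of a common circle and $\alpha$ is in the positive block, then $\alpha^+$ and $\beta$ have disjoint projections.

In the first two cases $V(\alpha,\beta)=V(\beta,\alpha)=0$, and in the third $V(\alpha,\beta)=0$. Take orthonormal bases of the blocks and list the negative blocks first. Then $V$ has the stated shape, and $P$ and $Q$ are direct sums over blocks.

The surface of a single block is isotopic to a checkerboard surface of that block. Its symmetrized Seifert form is therefore the Gordon–Litherland form [GL], which is the Euclidean form times minus the sign of the block. This proves (1).

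The matrix $J=V-V^T$ is the intersection form of a ribbon graph. Up to sign, it is the sum over the Seifert circles of the forms
$$\tfrac12\sum_{i<j}(y_iy'_j-y_jy'_i).$$
Here $y_1,\dots,y_n$ are the flows into the circle through its bands, in cyclic order, and $\sum y_i=0$. The Fourier basis diagonalizes this form on the sum-zero subspace, with eigenvalues $\frac{\sqrt{-1}}2\cot(\pi k/n)$ for $1\le k<n$.

If $u$ is supported on one block, we may omit the bands of the other blocks, so that $n\le\ell$. Every band meets two circles, so $|u^*Ju|\le\cot(\pi/\ell)\|u\|^2$. Together with (1), this proves (2) on each block, and hence in general.

Finally, a circle with $n$ bands contributes at most
$$\sum_{k\le n/2}\cot(\pi k/n)\le \frac n\pi(1+\log c)\le n\log c$$
to $\|J\|_1$. The numbers $n$ sum to $2c$, and $X$ is a submatrix of $J$. This proves (3). ∎

By (1), $V$ is invertible, so $f(t)/a_0=\det(V+tV^T)/\det V$. Write $t=x^2\ne0$. Conjugation by $\operatorname{diag}(xI,I)$ turns $V+tV^T$ into
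$$\begin{pmatrix}P+x^2P^T&xX\\xX^T&-(Q+x^2Q^T)\end{pmatrix}.\tag{2.1}$$

**Proof of Theorem 1 for $|\arg t|<2\pi/\ell$.** Choose $x$ with $|\arg x|<\pi/\ell$. Suppose that $(u,v)\ne0$ lies in the kernel of (2.1), and put $p=u^*Pu$ and $q=v^*Qv$. Then
$$x^{-1}p+x\bar p=-u^*Xv,\qquad x^{-1}q+x\bar q=\overline{u^*Xv}.$$
Adding, we find that $x^{-1}(p+q)+x\,\overline{(p+q)}$ has real part zero. But $p+q\neq0$ and $|\arg(p+q)|\le\pi/2-\pi/\ell$, so both summands have positive real part. This is a contradiction. ∎

*Remark.* The argument uses only the shape of $V$ and properties (1) and (2). Take $P=\frac12I$ and $Q=\frac12I$, and let $-2X$ be the biadjacency matrix of any bipartite graph. Then (2) holds with $\ell=2$, and we recover the theorem of [HL] that alternating-sign Coxeter transformations have negative real spectrum. Positivity arguments of this kind also appear in [LM, HM].

We also need a bound on the growth of $f$ near $0$.

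**Lemma 5.** For $t>0$ we have $\log(f(t)/a_0)\le tc+8\sqrt t\,c\log c$.

*Proof.* Put $W=\operatorname{diag}(P,-Q)$ and $Y=\begin{pmatrix}0&X\\X^T&0\end{pmatrix}$. By (2.1),
$$f(t)/a_0=\det\bigl(I+tW^{-1}W^T+\sqrt t\,W^{-1}Y\bigr).$$
By Lemma 4(1), $W$ is normal and $\|W^{-1}\|\le2$. In particular $W^{-1}W^T$ is orthogonal. Now use $\|Y\|_1\le4c\log c$ and the inequality $|\det(I+A)|\le\exp\|A\|_1$. ∎

## 3. Crowell's digraph

Let $\Gamma$ be the 4-valent graph underlying $D$. Direct each edge from its undercrossing end to its overcrossing end. Incoming and outgoing edges then alternate around each vertex. Since $D$ is reduced, the boundary of each of the $c+2$ regions is a simple directed cycle.

Each vertex has one outgoing edge on the left of its overstrand and one on the right. Fix a root vertex. An *arborescence* $T$ chooses an outgoing edge at every other vertex, in such a way that the chosen edges lead from every vertex to the root.

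The *level* of $T$ is its number of right edges, minus the minimum of that number over all arborescences. Crowell's theorem [Cr], with all arrows reversed, states:
$$a_k\text{ is the number of arborescences of level }k.$$

**Proof of Theorem 1 for $|\arg t|<2\pi/(HF)$.** Normalize the indices to lie in $[0,H]$. The two regions along an edge $e$ have indices $j(e)$ and $j(e)+1$ for some integer $j(e)$. At each vertex, the value of $j$ on the right outgoing edge exceeds its value on the left one by $1$. Define
$$(\mathcal Lu)_v=\sum_{e:\,v\to v'}t^{j(e)}(u_v-u_{v'}).$$
By the matrix-tree theorem, deleting the row and column of the root gives a matrix whose determinant is a power of $t$ times $f(t)$.

Suppose $f(t)=0$. Then there is a vector $u\ne0$, vanishing at the root, with $u^*\mathcal Lu=0$. The number $(1+t)t^{j(e)}$ is the sum of $t^{h(R)}$ over the two regions along $e$. Therefore
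$$0=\sum_Rt^{h(R)}q_R,\qquad q_R=\sum_{(v\to v')\in\partial R}\bar u_v(u_v-u_{v'}).\tag{3.1}$$
If $\partial R$ has length $n$, Fourier expansion writes $q_R$ as a nonnegative combination of the numbers $1-e^{2\pi ik/n}$ with $1\le k<n$. Hence $q_R=0$ only if $u$ is constant on $\partial R$, and otherwise $|\arg q_R|\le\pi/2-\pi/F$. Since $u$ is not constant, some $q_R$ is nonzero.

Put $\theta=\arg t$ and multiply (3.1) by $e^{-iH\theta/2}$. Every nonzero term now has argument of absolute value at most
$$H|\theta|/2+\pi/2-\pi/F<\pi/2 .$$
So the sum is not zero. This contradiction completes the proof of Theorem 1. ∎

## 4. Switching

Let $T$ be an arborescence and $v$ a non-root vertex. Write $p(v)$ for the head of the chosen edge at $v$, which is the parent of $v$. Write $p'(v)$ for the head of the other outgoing edge. To *switch* $v$ is to choose that other edge instead. A switch changes the number of right edges by $\pm1$.

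Call $v$ *free* if $p'(v)$ is not a descendant of $v$. This holds exactly when switching $v$ gives an arborescence. Put
$$K=c/(2F).$$

**Lemma 6.** Let $T$ be an arborescence.

1. $T$ has at least $K$ free vertices.
2. Every set of free vertices contains a subset $A$ of at least half its size such that switching any subset of $A$ gives an arborescence.

*Proof.* (1) Call a non-tree edge *backward* if its head is a descendant of its tail. The fundamental cycle of a backward edge is directed. The remaining non-tree edges correspond bijectively to the free vertices.

Let $n_R$ be the number of non-tree edges on $\partial R$. As a 1-chain, $\partial R$ is the sum of the fundamental cycles of these edges. If all of them are backward, there is no cancellation in this sum. Since $\partial R$ is a simple cycle, this forces $n_R=1$. So every region with $n_R\ge2$ has a non-tree edge that is not backward.

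There are $c+1$ non-tree edges, so
$$\sum_R(n_R-1)=2(c+1)-(c+2)=c .$$
Hence at least $c/F$ regions have $n_R\ge2$. Each edge lies on two regions, which proves (1).

(2) Order the children of each vertex, and list all vertices in depth-first preorder. Make a second list using the reversed orders of children. Ancestors come first in both lists, and incomparable vertices appear in opposite orders in the two lists. So if $v$ is free, $p'(v)$ precedes $v$ in at least one list.

One of the lists therefore works for at least half of the given vertices. After switching any of those, every non-root vertex still points to an earlier vertex of that list. The result is an arborescence. ∎

**Proof of Theorem 2(a).** Levels are nonnegative. By Lemma 6(2), an arborescence of level $k$ therefore has at most $2k$ free vertices whose switch lowers the level. So it has at least $K-2k$ whose switch raises the level. Counting switches between levels $k-1$ and $k$ gives
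$$(K-2k+2)\,a_{k-1}\le2k\,a_k .$$
If $4k\le K$, this implies $a_{k-1}<a_k$. ∎

The next estimate controls $f$ away from the positive real axis.

**Proposition 7.** Let $D$ be prime with $c\ge3$. For $0<r\le1$ and $|\theta|\le\pi$,
$$|f(re^{i\theta})|\le3f(r)\exp(-10^{-7}r^2K\theta^2).$$

*Proof.* First note that $p(v)\ne p'(v)$ for every $v$. Otherwise the two edges leaving $v$ would form a link component with exactly two crossings. A parallel curve on one side of this component would meet $D$ twice and have crossings on both sides, contradicting primeness.

Call a set of vertices *sparse* if their pairwise distances in the undirected graph $\Gamma$ are at least $3$. A ball of radius $2$ has at most $17$ vertices. So every set of vertices has a sparse subset of at least $1/17$ of its size.

Let $\mu$ be the probability measure $\mu(T)=r^{\operatorname{level}(T)}/f(r)$. Let $\Lambda(T)$ be the set of leaves of $T$, that is, its vertices without children. Put $j=\lfloor rK/1100\rfloor$. If $j=0$, the proposition follows from $|f(re^{i\theta})|\le f(r)$. So assume $j\ge1$.

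*Step 1: $\mu(|\Lambda|\le j)\le2^{-j}$.*

Let $T$ have at most $j$ leaves. Every vertex has at most two children, so at most $j-1$ vertices have two. Hence at most $2j$ vertices have a sibling or are children of the root. After discarding these, at least $K-2j\ge K/2$ free vertices remain. Apply Lemma 6(2) to them, and then pass to a sparse subset. We obtain a set $A$ with $|A|\ge K/68$.

For each $S\subset A$ with $|S|=j$, let $T_S$ be the arborescence obtained by switching $S$. There are at least $(K/(68j))^j$ choices of $S$, and $\mu(T_S)\ge r^j\mu(T)$.

For $v\in S$, the old parent $p(v)$ is a leaf of $T_S$. Indeed, it loses its only child, and no other vertex of $S$ is adjacent to it. These $j$ parents are distinct and are the only new leaves, so $|\Lambda(T_S)|\le2j$.

We can recover $(T,S)$ from $T_S$ by specifying these parents among the leaves, together with one incoming edge at each. This takes at most $4^j2^j$ choices. Summing $\mu(T_S)$ over all pairs $(T,S)$ gives
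$$\mu(|\Lambda|\le j)\Bigl(\frac{rK}{68j}\Bigr)^j\le8^j .$$
Since $rK\ge1100j$, Step 1 follows.

*Step 2: switching leaves independently.*

Let $U$ be a set of non-root vertices, no two of them adjacent. The set $\Lambda\cap U$ is determined by the choices at vertices outside $U$. Condition on those choices, and on the choices at $U\setminus\Lambda$.

Every assignment at $\Lambda\cap U$ now gives an arborescence. So these vertices choose their right edges independently, each with probability $r/(1+r)$. Consequently
$$\frac{|f(re^{i\theta})|}{f(r)}\le\mathbb E_\mu\,q^{|\Lambda\cap U|},\qquad q=\frac{|1+re^{i\theta}|}{1+r}\le1-\frac{r\theta^2}{2\pi^2}.\tag{4.1}$$

Now choose $U$ at random, independently of $T$. Mark each non-root vertex independently with probability $1/2$, and let $U$ consist of the marked vertices with no marked in-neighbour. No two vertices of $U$ are adjacent. The members of a sparse set of non-root vertices belong to $U$ independently, each with probability at least $1/8$. Thus, if $|\Lambda(T)|>j$,
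$$\mathbb E_U\,q^{|\Lambda(T)\cap U|}\le\Bigl(1-\frac{1-q}8\Bigr)^{j/17}\le\exp\Bigl(-\frac{jr\theta^2}{272\pi^2}\Bigr).$$
The right side is at least $2^{-j}$. Averaging (4.1) over $U$ and using Step 1, we get
$$|f(re^{i\theta})|\le2f(r)\exp\Bigl(-\frac{jr\theta^2}{272\pi^2}\Bigr).$$
Finally, $j\ge rK/1100-1$, while $2e^{1/272}<3$ and $1100\cdot272\pi^2<10^7$. ∎

## 5. From zeros to coefficients

The reflection argument in the next lemma is due to Michelen and Sahasrabudhe [MS]. The coefficient estimate is Rogosinski's classical bound for typically real functions. Reading log-concavity from a Fourier integral follows Odlyzko and Richmond [OR].

**Lemma 8.** There is an absolute constant $C_0$ with the following property. Let $f=\sum a_jt^j$ have degree $d\ge2$, positive coefficients, and no zeros in $|\arg t|<\delta$, where $0<\delta\le\pi$. Let $k$ be an integer, and let $r>0$ satisfy $rf'(r)/f(r)=k$. Suppose that
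$$|f(re^{i\theta})|\le3f(r)e^{-M\theta^2}\ \text{ for }|\theta|\le\pi,\qquad M\delta^2\ge C_0\log d .$$
Then $a_k^2>a_{k-1}a_{k+1}$.

*Proof.* It suffices to consider a sequence of instances with $M\delta^2/\log d\to\infty$, and to show that the conclusion eventually holds.

The distribution $p_j=a_jr^j/f(r)$ has mean $k$. Let $\sigma^2\le d^2$ be its variance, and put
$$\varphi(\theta)=e^{-ik\theta}f(re^{i\theta})/f(r).$$
Since $M\to\infty$, we may take $\theta=\sqrt{2/M}$. This gives
$$1-\sigma^2\theta^2/2\le|\varphi(\theta)|\le3e^{-2}<1/2 .$$
Hence $\sigma^2\ge M/2$, and so $\sigma\delta\to\infty$ and $\sigma\to\infty$.

The function $\kappa(\zeta)=\log f(e^\zeta)$ is holomorphic for $|\operatorname{Im}\zeta|<\delta$ and real on the real axis. Put $u(x,\theta)=\operatorname{Re}\kappa(x+i\theta)$. For $0<a<\delta/2$, consider the harmonic function
$$u(x,\theta)-u(x,2a-\theta)\qquad\text{on the strip }0\le\theta\le a .$$
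It is nonnegative for $\theta=0$, because $f$ has positive coefficients. It vanishes for $\theta=a$, and it tends to $0$ uniformly as $x\to\pm\infty$. By the maximum principle it is nonnegative on the strip. Hence $\partial_\theta u(x,a)\le0$. In other words,
$$\operatorname{Im}\kappa'(\zeta)\ge0\qquad\text{for }0\le\operatorname{Im}\zeta\le\rho:=\delta/2 .$$

Put $s=\log r$ and write $\kappa'(s+\zeta)=k+\sum_{n\ge1}b_n\zeta^n$. The $b_n$ are real, $b_1=\sigma^2$, and
$$b_n\rho^n=\frac2\pi\int_0^\pi\operatorname{Im}\kappa'(s+\rho e^{i\psi})\sin n\psi\,d\psi .$$
Since $|\sin n\psi|\le n\sin\psi$, we get $|b_n|\le n\sigma^2\rho^{1-n}$. Integrating the series gives
$$\Bigl|\log\varphi(\theta)+\frac{\sigma^2\theta^2}2\Bigr|\le\sigma^2\theta^2\frac{|\theta|}{\rho-|\theta|}\qquad(|\theta|<\rho).$$
It follows that $|\varphi(\theta)|\le e^{-\sigma^2\theta^2/4}$ for $|\theta|\le\delta/10$, and that $\varphi(y/\sigma)\to e^{-y^2/2}$ for each fixed $y$.

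By Fourier inversion,
$$2\pi\sigma^3(2p_k-p_{k-1}-p_{k+1})=\sigma^3\int_{-\pi}^{\pi}(2-2\cos\theta)\varphi(\theta)\,d\theta .$$
On $|\theta|\le\delta/10$, substitute $\theta=y/\sigma$. By dominated convergence, this part tends to $\int_{\mathbb R}y^2e^{-y^2/2}dy>0$. The rest has absolute value at most $24\pi d^3e^{-M\delta^2/100}$, which tends to $0$.

So eventually $2p_k>p_{k-1}+p_{k+1}\ge2\sqrt{p_{k-1}p_{k+1}}$. The powers of $r$ cancel, and the lemma follows. ∎

**Proof of Theorem 2(b).** Here $d\ge2$, so $c\ge3$. The function $\kappa(s)=\log f(e^s)$ is convex. Its derivative tends to $0$ as $s\to-\infty$ and equals $d/2$ at $s=0$. So $\kappa'(s)=k$ for some $r=e^s\le1$. By convexity and Lemma 5,
$$k\le\kappa(s+1)-\kappa(s)\le\log\frac{f(er)}{a_0}\le18\sqrt r\,c\log c .$$
Theorem 1 and Proposition 7 allow us to take
$$\delta=\frac{2\pi}m,\qquad M=10^{-7}r^2\frac c{2F}$$
in Lemma 8. For an absolute constant $\gamma>0$, we then have
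$$M\delta^2\ge\frac{\gamma\,k^4}{m^2Fc^3\log^4c}\ge\gamma C\log c .$$
It suffices to choose $C=C_0/\gamma$. ∎

**Proof of Theorem 2(c).** Put $k_0=\lfloor d/2\rfloor$. By (a), we need only prove $a_{k-1}<a_k$ for $c/(8F)<k\le k_0$. The hypothesis ensures that (b) applies to each such $k$.

By symmetry, $a_{k_0+1}$ equals $a_{k_0}$ or $a_{k_0-1}$. In either case (b) gives $a_{k_0-1}<a_{k_0}$. Moreover, if $a_k<a_{k+1}$, then (b) gives $a_{k-1}<a_k^2/a_{k+1}<a_k$. Downward induction finishes the proof. ∎

## 6. A typical alternating link

**Proposition 9.** There is $\eta>0$ such that, for large $c$, all but a proportion $\exp(-c^\eta)$ of the prime alternating links with $c$ crossings have a prime reduced alternating diagram with
$$F\le c^{0.025},\qquad H\le c^{0.34}\ \text{ for every orientation.}$$

**Proof of Theorem 3 from Proposition 9.** For these diagrams $m\le c^{0.365}$. Hence $m^2F^5\le c^{0.855}$ and $m^2Fc^3\le c^{3.755}$. For large $c$, Theorem 2(c) applies, and Theorem 2(b) applies for $c^{0.95}\le k\le d/2$. Symmetry covers $k>d/2$. Theorem 2(a) gives $d\ge\lfloor c/(8F)\rfloor\ge c^{0.97}$. ∎

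The rest of the paper proves Proposition 9. We use three published results.

**(ST)** Sundberg and Thistlethwaite [ST]: the number of prime unoriented alternating links with $c$ crossings is at least a positive constant times $c^{-7/2}\lambda^c$, where $\lambda=(101+\sqrt{21001})/40$.

**(T)** Tutte [Tu]: if $g_k$ is the number of rooted 3-connected planar maps with $k+1$ edges, then
$$g(u)=\sum_kg_ku^k=2-u-\frac2{1+u}-\frac{1+10u-2u^2-(1-4u)^{3/2}}{2(u+2)^3}=u^5+4u^7+\cdots.$$
In particular $g(1/4)=1/540$, $g'(1/4)=167/2025$, and $g_k\le4^k$.

**(CFGN)** Chapuy, Fusy, Giménez and Noy [CFGN, §3]: for some $\eta_0>0$ and all large $k$, at most a proportion $\exp(-k^{\eta_0})$ of the rooted 3-connected planar maps with $k$ edges have diameter greater than $k^{0.3}$.

We transfer the last estimate to links along the decomposition into 3-connected pieces, much as [CFGN] do for planar graphs.

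### Normal networks

Prime reduced alternating diagrams correspond, up to mirror image, to their Tait graphs, which are the loopless 2-connected plane graphs $G$. The regions of the diagram are the vertices and faces of $G$. Thus $F$ is the largest degree of a vertex or face. For any orientation, the indices of a vertex and an incident face differ by one.

Deleting a directed root edge of $G$ leaves a two-pole *network* with $n=c-1$ edges. By [Tu], every network is, in a unique way, one of the following:

- a single edge;
- a series composition of at least two networks that are not series compositions;
- a parallel composition of at least two networks that are not parallel compositions;
- a rooted 3-connected map with its root edge deleted and a network substituted for every other edge.

Call a network *normal* if, in every series or parallel composition in its recursive decomposition, the factors that are single edges come last.

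A flype moves a single edge past a neighbouring factor and turns that factor over, without changing the link. Apply flypes first to the outermost composition and then inside its factors. This shows that every prime alternating link with $n+1$ crossings comes from a normal network with $n$ edges.

### A branching process

Put
$$x=1/\lambda=0.1626\ldots,\qquad w=\tfrac14,\qquad y=\tfrac{17}{135}-\tfrac x2=0.0445\ldots,$$
and
$$E(y)=\sum_{i+j\ge2}y^ix^j=\frac1{(1-y)(1-x)}-1-y-x .$$
The equation $135x^2+101x=20$ gives $(1-y)(1-x)=4/5$. It follows that
$$w=x+2E(y)+g(w),\qquad y=E(y)+g(w),\qquad 2E'(y)+g'(w)<\tfrac34 .\tag{6.1}$$

We generate a random normal network by a branching process, starting from one *general* node. A general node chooses one of the following.

- A single edge, with probability $x/w$.
- A series composition of $i$ children followed by $j$ single edges, where $i+j\ge2$, with probability $y^ix^j/w$. These children are *restricted*: they may not choose a single edge or a series composition.
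- The analogous parallel composition, with the same probability. Its children are restricted from choosing a single edge or a parallel composition.
- A given rooted 3-connected map with $k+1$ edges, with probability $w^k/w$. Each non-root edge receives a general child.

A restricted node chooses among its permitted options, with the denominator $w$ replaced by $y$. By (6.1), the probabilities at each node sum to one. They telescope, so each normal network with $n$ edges is produced with probability exactly
$$x^n/w=4\lambda^{-n}.\tag{6.2}$$
The tree of such a network has at most $2n$ nodes.

The *template* of a node is the plane graph it chooses, including a root edge. It is a cycle, a bundle of parallel edges, or a 3-connected map.

Give general nodes *mass* $1/w=4$, and restricted nodes mass $1/y<23$. The expected total mass of the children of a general node is $(2E'(y)+g'(w))/w$. For a restricted node it is $(E'(y)+g'(w))/y$. By (6.1),
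$$\text{the expected total mass of a node's children is at most }\tfrac34\text{ of its own mass.}\tag{6.3}$$

Put $L=\lfloor n^{1/200}\rfloor$. Call a quantity *negligible* if it is at most $\exp(-n^\eta)$ for some $\eta>0$ and all large $n$. Multiplication by a polynomial in $n$ preserves negligibility. We exclude three events.

**(i) A bad template occurs among the first $2n$ nodes, in breadth-first order.** A template with at most $n+1$ edges is *bad* if it has a vertex or face of degree greater than $L$, or has diameter greater than $n^{1/3}$. It suffices to show that any one node chooses a bad template with negligible probability.

For cycles and bundles this is clear, since their lengths have exponential tails.

A given 3-connected template with $k+1$ edges is chosen with probability at most $23\cdot4^{-k}$. A template with diameter greater than $n^{1/3}$ has more than $n^{1/3}$ edges. So by (CFGN) and $g_k\le 4^k$, the bad templates of large diameter have negligible total probability.

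Next, suppose the root face has degree greater than $L$. Put $j=\lfloor L/10\rfloor$, and add $j$ chords from the root vertex across this face. For large $n$ there are at least $\binom{L-3}j\ge8^j$ ways to do so. Faces of 3-connected plane graphs are bounded by induced cycles, so the result is simple and 3-connected. The added chords can be recognized as the $j$ edges following the root edge around the root vertex.

Hence at most $8^{-j}g_{k+j}\le2^{-j}4^k$ rooted 3-connected maps with $k+1$ edges have such a root face. By rerooting and duality, at most $4(k+1)2^{-j}4^k$ have any vertex or face of degree greater than $L$. Summing over $k\le n$ gives a negligible probability.

**(ii) The tree reaches generation $L$.** By (6.3), that generation has expected mass at most $4(3/4)^L$. Every node has mass at least $4$, so this event has probability at most $(3/4)^L$.

**(iii) An exploration lasts more than $L^3$ steps.** Fix one of the first $2n$ nodes, and one of the four regions at its root edge, that is, one of the two poles or the two sides. Start a queue with this node. At each step, remove a node from the queue and reveal its template. If all vertex and face degrees of the template are at most $L$, add to the queue those children whose edges are incident with the chosen region. Otherwise add nothing.

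By (6.3), while the queue is nonempty, its total mass has conditional expected change at most $-1$ per step. Each change has absolute value at most $23L$, and the initial mass is at most $23$. By Azuma's inequality, the probability that the queue is nonempty after $L^3$ steps is at most $\exp(-\Omega(L))$. The union over the at most $8n$ explorations is negligible.

### Completion of the proof of Proposition 9

Suppose the process produces a network with $n$ edges and none of (i)–(iii) occurs. Let $G$ be the network with its root edge restored. Every template has at most $n+1$ edges. So every template has all degrees at most $L$, and diameter at most $n^{1/3}$.

Take a vertex or face of $G$, and consider the template nearest the root of the tree in which it appears. There it is incident with at most $L$ edges. By (iii), each of these accounts for at most $L\cdot L^3$ incident edges of $G$. Hence
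$$F\le L^5\le c^{0.025}.$$

A vertex and a face that are incident in a template remain incident in $G$. Adjacent vertices of a template share a face, so their indices differ by at most $2$. The index therefore varies by at most $2n^{1/3}+2$ over the vertices and faces of one template. Each child's template shares a vertex with its parent's template. By (ii), for large $n$ and every orientation,
$$H\le2L(2n^{1/3}+2)\le c^{0.34}.$$

By (6.2), the number of normal networks with $n$ edges that violate either bound is at most $\lambda^n$ times a negligible quantity. Each network determines a link up to mirror image, and every prime alternating link with $c$ crossings comes from one. By (ST), the links with no diagram satisfying both bounds form a negligible proportion. This proves Proposition 9, and with it Theorem 3. ∎
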